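\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{fullpage}
\usepackage{paralist}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Mat}{\mathsf{Mat}}
\newcommand{\pr}{\mathsf{price}}
\newcommand{\coRP}{\mathsf{coRP}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\eqdef}{\triangleq}

\title{Identity Testing for Noncommutative Circuits\\ of Superpolynomial Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bogdanov and Wee (2005) gave a randomized identity test for noncommutative circuits that runs in time polynomial in the size $s$ and the degree $d$. For general circuits, it has been open whether polynomial time is possible once the degree is superpolynomial.

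We prove that over a field of characteristic $p>0$, a nonzero circuit of size $s$ and degree $d$ is nonzero on matrices of dimension
\[
(p\log (sd))^{O(\log\log d)}.
\]
Over every fixed finite field, this gives a randomized polynomial-time black-box test for all circuits of degree $2^{2^{O(\sqrt{\log s})}}$, which includes all circuits of polylogarithmic depth. For unrestricted degree, the test takes time $s^{O(\log s)}$. The main step, valid over every field, shows that a nonzero function with small noncommutative circuits is nonzero at a tuple with only polylogarithmically many distinct entries.
\end{abstract}

\section{Introduction}

A noncommutative circuit computes a polynomial in variables that do not commute, that is, a linear combination of words. The identity testing problem asks whether this polynomial is zero. Scalar inputs cannot distinguish $xy$ from $yx$, so a black-box test has to substitute matrices, and its cost depends on how large the matrices must be.

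For formulas and algebraic branching programs, Raz and Shpilka \cite{RS05} gave a deterministic white-box test, and deterministic black-box tests are now known as well \cite{FS13,OAI26h,BLM26}. For general circuits, the basic result is due to Bogdanov and Wee \cite{BW05}. A nonzero polynomial of degree $d$ does not vanish on all matrices of dimension $\lfloor d/2\rfloor+1$ \cite{AL50}, so one evaluation on random matrices of this dimension is enough.

However, a circuit of size $s$ can have degree exponential in $s$, and a circuit of depth $\log^2 s$ can already have degree $s^{\log s}$. In the commutative setting this is harmless, since the Schwartz--Zippel test takes time polynomial in $s$ and $\log d$. Matching this for noncommutative circuits is a well-known open problem \cite{AJMR17}. Efficient tests have been found for polynomials with at most exponentially many monomials \cite{AJMR17}, for $+$-regular circuits (white-box in \cite{AJMR16}, black-box for constant depth in \cite{BR24}), and for homogeneous circuits of constant depth \cite{LS26}. For general circuits, we know of no published test whose running time is subpolynomial in the degree.

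\paragraph{Our Contribution.} We give such a test in fixed positive characteristic, with no assumption on the structure of the circuit.
\begin{itemize}
\item We reduce the matrix dimension from $\Theta(d)$ to $(\log(sd))^{O(\log\log d)}$.
\item We deduce that over a fixed finite field, identity testing is in $\coRP$ for circuits of quasipolynomial degree and well beyond, and in randomized quasipolynomial time for all circuits.
\item We prove that over every field, a nonzero circuit stays nonzero under some linear substitution into $(\log(sd))^{O(1)}$ variables.
\end{itemize}

\subsection{Main Results}

The size of a circuit is its number of gates, each of fan-in at most two. We say that $f$ is an \emph{identity} of $\Mat_n$ if it vanishes on all $n\times n$ matrices over the algebraic closure of its field of coefficients. Logarithms are binary, and we assume $s,d\ge4$.

\begin{theorem}\label{thm:main}
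For every prime $p$ and all $s,d$, there is $N=(p\log(sd))^{O(\log\log d)}$ such that the following holds. If $f$ is a nonzero polynomial of degree at most $d$ computed by a noncommutative circuit of size $s$ over a field of characteristic $p$, then $f$ is not an identity of $\Mat_N$.
\end{theorem}

The implied constant is absolute. Only the degree of the output matters, not the degrees of intermediate gates.

\begin{corollary}\label{cor:alg}
Fix a finite field. There is a randomized algorithm that, given $s$ and $d$, makes one matrix query to a circuit of size $s$ computing a polynomial $f$ of degree at most $d$, such that:
\begin{compactitem}
\item (Completeness). If $f=0$, the algorithm accepts.
\item (Soundness). If $f\neq0$, it rejects with probability at least $1/2$.
\end{compactitem}
Including the evaluation of the circuit, it takes time $s^{O(1)}(\log(sd))^{O(\log\log d)}$. This is polynomial for $d\le 2^{2^{O(\sqrt{\log s})}}$, and it is $s^{O(\log s)}$ for $d=2^s$, which covers all circuits.
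\end{corollary}

Bogdanov and Wee conjectured that identities of $\Mat_n$ require branching programs of exponential size. For fixed $p$, Theorem~\ref{thm:main} gives a weaker bound that holds even for circuits: every nonzero identity of $\Mat_n$ satisfies $sd\ge 2^{2^{\Omega(\sqrt{\log n})}}$. Our last result holds in every characteristic.

\begin{theorem}\label{thm:letters}
Let $f(x_1,\dots,x_m)\ne0$ have degree at most $d$ and a noncommutative circuit of size $s$ over an algebraically closed field. Then there are linear forms $L_1,\dots,L_m$ in $O(\log^{34}(sd))$ noncommuting variables such that $f(L_1,\dots,L_m)\neq0$.
\end{theorem}

\subsection{Technical Overview}

\paragraph{Squaring the Degree.} Suppose that $n\times n$ matrices detect small circuits of degree $L$, and let $f$ have degree $L^2$. Cut each word into $L$ segments. We could spend dimension $n$ on reading a segment and another factor $n$ on reading the sequence of segments, but dimension $n^2$ gains nothing. We want both tasks to use the same $n$ coordinates. This is possible if the segments act as scalar matrices.

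In characteristic $p$, the Weyl algebra acts irreducibly in dimension $n=p^e$, and its relations are preserved when scalars are added to its generators. This gives matrices $X(\tau)$, depending on a point $\tau$, such that the leading term in $\tau$ of \emph{every} nonzero polynomial in $X(\tau)$ is a scalar matrix. If segment $j$ is read at the point $\tau_j$, the leading term of the whole computation is a nonzero commutative polynomial $v(\tau_1,\dots,\tau_L)$. Each distinct point costs one diagonal block of dimension $n$. So if $v$ is nonzero at a tuple with $C$ distinct points, dimension $Cn$ suffices. We repeat this step $\log\log d$ times.

\paragraph{Few Points Suffice.} Most of the work is to show that $C$ can be polylogarithmic. Think of equal points as positions of equal color, and suppose that $v$ vanishes whenever some color class is large. Propose a sparse random coloring, and keep a maximal part of it on which $v$ does not vanish. A color that is rare tends to be kept, and a color that is common tends to be discarded. By looking at which of its colors were kept, a block of positions therefore learns something about how common these colors are elsewhere.

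The coloring is sparse, so this information must come from many different intervals. A counting argument then finds $300$ pairwise crossing channels, each from an interval to a block. Random coding turns them into reliable channels that carry many more than $\log(sd)$ bits. Finally, the Euclidean Pricing Theorem of OpenAI \cite{OAI26} shows that a small noncommutative circuit cannot support such crossing channels.

\begin{remark}[Related results]
Raz \cite{Raz26} used Euclidean prices to prove exponential lower bounds for noncommutative circuits, and credits Liu and Sra with earlier independent proofs of such bounds. Section~\ref{sec:crossing} adapts his argument, including the placement on a circle and the two auxiliary sites, to crossing tensors that are reweighted and partly erased. The interval decomposition is due to Hrube\v{s}, Wigderson and Yehudayoff \cite{HWY11}, and the view of matrix substitutions as automata comes from \cite{AMS08}. The link between Weyl algebras in characteristic $p$ and matrix algebras is classical \cite{Rev73}. Section~\ref{sec:points} uses Shannon's random coding argument and derivative formulas in the style of Margulis and Russo.
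\end{remark}

\paragraph{Organization of the Paper.} Section~\ref{sec:prelim} collects the results that we cite, and Section~\ref{sec:model} defines the circuit class. Section~\ref{sec:crossing} rules out crossing channels. Section~\ref{sec:points} shows that few points suffice and proves Theorem~\ref{thm:letters}. Section~\ref{sec:alg} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:alg}.

\subsection{Discussion and Open Problems}

We do not settle the problem in full. First, for unrestricted degree our test is only quasipolynomial, because each squaring step multiplies the dimension by a power of $\log(sd)$. Second, Theorem~\ref{thm:main} says nothing in characteristic zero and is weak when $p$ is large. In characteristic zero, the leading term of a nonzero commutator has trace zero and so cannot be scalar. Our test does apply to integer circuits whose output, when nonzero, is nonzero modulo a fixed prime. This covers the equivalence problem for unambiguous acyclic context-free grammars, where all coefficients lie in $\{0,\pm1\}$. We have not optimized any constants.

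\section{Preliminaries}\label{sec:prelim}

Except in Section~\ref{sec:test}, $\F$ is an algebraically closed field. Closure means Zariski closure. The \emph{rank of a tensor across} a set $J$ of its indices is the rank of the matrix with rows indexed by the values on $J$ and columns by the remaining values.

\subsection{Matrix Identities}

An identity of $\Mat_n$ is an identity of $\Mat_{n'}$ for all $n'\le n$. By scaling, its homogeneous parts are identities too. A nonzero homogeneous polynomial of degree $d$ is not an identity of $\Mat_{d+1}$, since the transition matrices of a path that spells a word extract the coefficient of that word.

\subsection{Probabilistic Tools}

We use the following standard bounds.
\begin{compactitem}
\item (Chernoff). If $X$ is a sum of independent $[0,1]$-valued variables and $t\ge6\E X$, then $\Pr[X\ge t]\le2^{-t}$.
\item (Hoeffding). If $X$ is a sum of at most $M$ independent $\pm1$-valued variables and $t>0$, then $\Pr[X-\E X\ge t]\le e^{-t^2/(2M)}$, and likewise for the lower tail.
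\item (Schwartz--Zippel \cite{Sch80,Zip79}). A nonzero commutative polynomial of degree $d$ vanishes at a uniform point of a grid $B^a$ with probability at most $d/|B|$.
\end{compactitem}

\subsection{Euclidean Prices}

A \emph{placed tensor} is a tensor over $\F$ with a site in $\R^2$ assigned to each index. A \emph{wire} of dimension $q$ is the $q\times q$ identity matrix. We use the following result of \cite{OAI26}, in the formulation of \cite[Definition~4.6 and Theorem~2]{Raz26}. Its last item rests on \cite{CHNVZ25}.

\begin{theorem}[Euclidean Pricing Theorem]\label{thm:price}
There is a function $\pr$ from placed tensors to $\{-\infty\}\cup\R_{\ge0}$ with the following properties.
\begin{compactenum}
\item Prices add under tensor products with disjoint sets of indices.
\item Applying at each site a linear map to the joint space of the indices placed there does not increase the price. A site whose space is one-dimensional may be discarded.
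\item A wire of dimension $q$ between sites $u$ and $u'$ has price $\|u-u'\|\log q$.
\item If $T_1,\dots,T_h$ have the same format and the same placement inside the unit disc, then $\pr(\sum_iT_i)\le\max_i\pr(T_i)+\pi\log h$.
\item For a fixed format and placement, each set $\{T:\pr(T)\le b\}$ is closed.
\end{compactenum}
\end{theorem}

In the cited form of item 4, the factor $\pi$ is replaced by the normalized mean width of the set of sites, which is at most $\pi$ inside the unit disc.

\section{Circuit and Query Models}\label{sec:model}

\subsection{Definition of the Models}

A \emph{circuit with $S$ multiplications} is a sequence $g_i=a_ib_i$, $i\in[S]$, where $a_i$ and $b_i$ are linear combinations of $1$, the variables, and $g_1,\dots,g_{i-1}$. Its output is a linear combination of $1$, the variables, and all the $g_i$. A circuit of size $s$ has this form with $S=s$. A \emph{matrix query} returns the value of the output on given matrices over an extension field.

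We identify a homogeneous polynomial of degree $d$ with its coefficient tensor, which has one index for each position in $[d]$.

\begin{definition}
For a finite set of variables, $\cC(d,S)$ is the closure of the set of degree-$d$ homogeneous parts of outputs of circuits with $S$ multiplications.
\end{definition}

The number of variables never enters our bounds, so we omit it from the notation. The set $\cC(d,S)$ is a closed cone. Hence if $f_t$ depends polynomially on $t\in\F$ and always lies in $\cC(d,S)$, then so does its leading coefficient in $t$.

\subsection{Two Structural Lemmas}

\begin{lemma}\label{lem:subst}
Let $f\in\cC(d,S)$. Let $M_1,\dots,M_m$ be $r\times r$ matrices and $a$ a row vector, all with entries that are affine forms in noncommuting variables, and let $b\in\F^r$. For every $e$, the degree-$e$ part of $af(M_1,\dots,M_m)b$ lies in $\cC(e,2S(d+1)^3r^3)$.
\end{lemma}

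\begin{proof}
The result depends linearly on $f$, so we may assume that $f$ is the degree-$d$ part of the output of a circuit. Substitute $J\otimes M_i$ for $x_i$, where $J$ is the nilpotent shift matrix of dimension $d+1$. The top right block of the output is $f(M_1,\dots,M_m)$. Each multiplication becomes at most $(d+1)^3r^3$ multiplications of entries, and multiplying by $a$ takes $r$ more.
\end{proof}

\begin{lemma}[cf.~\cite{HWY11}]\label{lem:interval}
Let $G$ be the degree-$\ell$ part of the output of a circuit with $S$ multiplications. Mark $2k\ge4$ positions of $[\ell]$, and call an interval \emph{balanced} if its number of marks lies in $(2k/3,4k/3]$. Then $G$ is a sum of at most $S\ell^2$ tensors, each of rank at most one across a balanced interval.
\end{lemma}

\begin{proof}
For a polynomial $g$ and an interval $I$, let $g^I$ be the degree-$|I|$ part of $g$ placed on $I$. We claim that if $I$ has more than $2k/3$ marks, then each $g_i^I$ is a sum of tensors $g_j^J\otimes h$, where $J\subseteq I$ is balanced and $h$ is a tensor on $I\setminus J$.

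We use induction on $i$. The claim is trivial if $I$ is balanced. Otherwise, write $g_i^I=\sum a_i^{I_1}\otimes b_i^{I_2}$, summing over splittings of $I$ into a prefix $I_1$ and a suffix $I_2$. One of the two has more than $2k/3$ marks. It has length at least two, so the factor placed on it is a linear combination of parts of earlier gates, and the induction hypothesis applies. To finish, take $I=[\ell]$ and group the terms by $(j,J)$.
\end{proof}

\section{Crossing Tensors}\label{sec:crossing}

From now on, $k\eqdef300$. Let $P_1<\dots<P_{2k}$ be disjoint nonempty intervals of $[\ell]$, called \emph{parties}. Either the first $k$ or the last $k$ parties are \emph{senders}, and the others are \emph{receivers}. The $i$-th sender is paired with the $i$-th receiver, so every two pairs cross.

\begin{definition}
A \emph{measurement of rank $r$} on a tensor with $\ell$ indices consists of a linear functional at each position outside the parties and, for each party $P$ and label in $[q]$, a functional on the indices in $P$ that is a sum of at most $r$ product functionals. Its outcome is a tensor $T(y,z)$, where $y,z\in[q]^k$ list the labels of the senders and of the receivers.
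\end{definition}

For $Y\subseteq[q]^k$, let $E_Y(y,z)$ be $1$ if $y=z\in Y$, and $0$ otherwise.

\begin{lemma}\label{lem:crossing}
Let $G\in\cC(\ell,S)$ and $|Y|\ge\beta q^k>0$. Suppose that $E_Y$ lies in the closure of the set of tensors $c(y)T(y,z)$, where $c:[q]^k\to\F$ is arbitrary and $T$ is the outcome of a rank-$r$ measurement on $G$. Then
\[
q\le r^2(S\ell^2\nu)^{2\pi},\qquad\text{where }\nu\eqdef\lceil(1+k\ln q)/\beta\rceil .
\]
\end{lemma}

\begin{proof}
An \emph{arc} is a set of consecutive parties whose size lies in $(2k/3,4k/3]$. Call a tensor \emph{simple} if it has the form $c(y)T(y,z)$, where $T$ has rank at most $(qr)^2$ across some arc. Let $\cS$ be the closure of the set of sums of $S\ell^2$ simple tensors.

We first show that $E_Y\in\cS$. Mark one position in each party, and consider a tensor of rank one across a balanced interval. The parties whose marks lie in this interval form an arc. At most two parties straddle an endpoint of the interval. Once we fix a label and a product functional for each of these, the outcome of the measurement factors across the arc. The outcome therefore has rank at most $(qr)^2$ across the arc. Lemma~\ref{lem:interval} and passage to the closure now give $E_Y\in\cS$.

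Next we bound prices. Place the parties in order at the vertices of a regular $2k$-gon on the unit circle. Consider a nonzero simple tensor $T'$ with arc $J$. One side of $J$ has at most $k/2$ senders, so $c$ has rank at most $q^{k/2}$ across $J$. Thus $T'$ has rank $r'\le q^{k/2+2}r^2$ across $J$. Let $\sigma$ be the sum of the sites in $J$. Then
\[
\|\sigma\|=\frac{\sin(\pi|J|/2k)}{\sin(\pi/2k)}\ge\frac{\sqrt3\,k}{\pi}>165.3 .
\]
Put $\eta\eqdef1/25$ and $u\eqdef\eta\sigma/\|\sigma\|$. Join the sites in $J$ to $u$ and the other sites to $-u$ by wires of dimension $q$, and join $u$ to $-u$ by a wire of dimension $r'$. A rank factorization of $T'$ gives linear maps at $u$ and $-u$ that turn this product of wires into $T'$. For a unit vector $x$ we have $\|x\mp u\|\le1\mp\langle x,u\rangle+\eta^2/2$, and the sites outside $J$ sum to $-\sigma$. Items 1--3 of Theorem~\ref{thm:price} give
\[
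\pr(T')\le(2k+k\eta^2-2\eta\|\sigma\|)\log q+2\eta\log r'\le(2k-\tfrac12)\log q+\log r,
\]
because $0.48-0.08\,(165.3-152)<-1/2$. By items 4 and 5, every member of $\cS$ has price at most $(2k-\frac12)\log q+\log r+\pi\log(S\ell^2)$.

Finally, identify $[q]$ with $\Z/q\Z$. A given point is missed by $\nu$ random translates of $Y$ with probability at most $e^{-\beta\nu}<q^{-k}$, so some $\nu$ translates cover $[q]^k$. The set $\cS$ is preserved by permuting the labels of a party and by multiplying by a function of $y$. Hence $E_{[q]^k}$ is a sum of $\nu$ members of $\cS$. It is also a product of $k$ wires of length two, so
\[
2k\log q\le(2k-\tfrac12)\log q+\log r+\pi\log(S\ell^2\nu).\qedhere
\]
\end{proof}

\section{Few Points Suffice}\label{sec:points}

Let $v$ be a commutative polynomial on $(\F^a)^\ell$. We call elements of $\F^a$ \emph{points}. For a list of points $\vec\tau=(\tau_1,\dots,\tau_C)$, define the noncommutative polynomial
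\begin{equation}\label{eq:G}
G_{\vec\tau}\eqdef\sum_{c_1,\dots,c_\ell\in[C]}v(\tau_{c_1},\dots,\tau_{c_\ell})\,z_{c_1}\cdots z_{c_\ell}.
\end{equation}

\begin{theorem}\label{thm:points}
Let $S\ge2$. Suppose that $v\ne0$ and that $G_{\vec\tau}\in\cC(\ell,S)$ for every list $\vec\tau$ of at most $2\ell$ points. Then $v$ is nonzero at a tuple with $O(\log^{34}(S\ell))$ distinct points.
\end{theorem}

Neither $a$ nor the degree of $v$ appears in the bound. Fix $v$ as in the theorem, and let $\Lambda$ be the maximum of $\lceil\log(S\ell)\rceil$ and a sufficiently large absolute integer constant. The theorem follows by repeated use of the next lemma.

\begin{lemma}\label{lem:class}
Let $V\subseteq[\ell]$ be nonempty, and fix points at the positions outside $V$ so that $v$ remains a nonzero polynomial. Then there is a subset of $V$ of size at least $|V|/(26\Lambda^{33})$ such that $v$ remains nonzero when the points in this subset are identified.
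\end{lemma}

We prove the lemma in Sections~\ref{sec:random}--\ref{sec:coding}.

\subsection{A Random Coloring}\label{sec:random}

A partial coloring of $V$ is \emph{alive} if $v$ remains a nonzero polynomial when positions of equal color are identified. A restriction of an alive coloring is alive. Given any partial coloring $\kappa$, its \emph{accepted set} is the set $A$ of colored positions that maximizes $\mathrm{wt}(A)\eqdef\sum_{x\in A}2^x$ subject to $\kappa|_A$ being alive. A color class of size one imposes no constraint, so every color used by $\kappa$ has an accepted position. Set
\[
\delta\eqdef\Lambda^{-6},\qquad\mu\eqdef\Lambda^{20},\qquad M\eqdef13\mu\Lambda,\qquad\lambda\eqdef4\Lambda,\qquad\theta\eqdef\mu\delta/\Lambda^2 .
\]
Note that $2M/\delta^2=26\Lambda^{33}$ and $\theta^2/(2M)=\Lambda^3/26$.

If $|V|\le2M/\delta^2$, a singleton proves Lemma~\ref{lem:class}. Otherwise let $R=2^H$ be the largest power of two with $RM\le|V|$. Then $R>|V|/(2M)>\delta^{-2}$ and $H\le\Lambda$. Divide the first $RM$ elements of $V$ into $R$ consecutive \emph{blocks} of size $M$. It suffices to derive a contradiction from the following assumption:
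\begin{equation}\label{eq:small}
\text{every color class of an alive coloring has at most $\delta^2R$ positions.}
\end{equation}

A \emph{dyadic interval} is a subset of $[R]$ of the form $\{i2^h+1,\dots,(i+1)2^h\}$ with $0\le h<H$. Each block lies in $H$ dyadic intervals. We use $K\eqdef\mu(R-1/\delta)\le\ell$ colors. For each color $u$, sample independently:
\begin{compactitem}
\item a real number $\varphi_u\in[-\ln R,\ln\delta]$ with density $g(\varphi)\eqdef(\mu/K)e^{-\varphi}$;
\item for each dyadic interval $I$, a real number $\xi_{u,I}$ with density $(\lambda/2)e^{-\lambda|\xi|}$;
\item for each block $b$, a uniform number $U_{u,b}\in[0,1]$.
\end{compactitem}
Define
\[
\zeta_{u,b}\eqdef\sum_{I\ni b}\xi_{u,I},\qquad\rho_{u,b}\eqdef\frac{1}{1+e^{-\varphi_u-\zeta_{u,b}}},\qquad N_{u,b}\eqdef\mathbf 1[U_{u,b}\le\rho_{u,b}].
\]
We say that $u$ \emph{requests} $b$ if $N_{u,b}=1$, and write $N_u=(N_{u,b})_b$ and $N=(N_u)_u$. If at most $M$ colors request a block, they are assigned to its first positions in increasing order. Otherwise the block stays uncolored. This defines a partial coloring $\kappa$.

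Let $a_{u,b}\in\{0,1\}$ indicate that block $b$ has an accepted position of color $u$. It is a function of $N$, and it satisfies $a_{u,b}\le N_{u,b}$ and $\sum_ua_{u,b}\le M$.

We have $\E e^{2\zeta_{u,b}}=(1-4/\lambda^2)^{-H}\le2$ and $\rho_{u,b}\le e^{\varphi_u+\zeta_{u,b}}$. Therefore
\begin{equation}\label{eq:moments}
\E\rho_{u,b}\le2\mu\Lambda/K,\qquad\E\rho_{u,b}^2\le2\mu\delta/K .
\end{equation}

\subsection{Influences}

Let $s_{u,b}\eqdef\E[N_{u,b}-\rho_{u,b}\mid N_u]$. Since colors are independent, conditioning on all of $N$ gives the same value. For blocks $b\neq j$ and a dyadic interval $I\not\ni j$, define
\[
w(j,b)\eqdef-\sum_ua_{u,j}s_{u,b},\qquad w(j,I)\eqdef\sum_{b\in I}w(j,b),\qquad\Gamma(j,I)\eqdef-\sum_ua_{u,j}\sgn\xi_{u,I}.
\]
We think of $w(j,b)$ as the influence of $b$ on $j$. It is a function of $N$ and may be negative. The sum $\Gamma(j,I)$ is the signal that $j$ receives from $I$.

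We will use one derivative formula. Given $\varphi_u$ and all $\xi_{u,I}$, consider the probability that $N_u$ equals a fixed vector $(n_b)_b$. Its logarithmic derivative is $\sum_{b\in I}(n_b-\rho_{u,b})$ with respect to $\xi_{u,I}$, and $\sum_{b\in[R]}(n_b-\rho_{u,b})$ with respect to $\varphi_u$.

\begin{lemma}\label{lem:signal}
$w(j,I)=\lambda\,\E[\Gamma(j,I)\mid N]$. In particular, $|w(j,I)|\le\lambda M$.
\end{lemma}

\begin{proof}
For a bounded function $\Psi$ with bounded derivative, integration by parts gives $\E\Psi'(\xi_{u,I})=\lambda\E[\sgn(\xi_{u,I})\Psi(\xi_{u,I})]$. Take $\Psi$ to be the probability above, and average over the other parameters. This yields $\sum_{b\in I}s_{u,b}=\lambda\E[\sgn\xi_{u,I}\mid N_u]$. Now multiply by $-a_{u,j}$ and sum over $u$.
\end{proof}

The next lemma is the only place where we use assumption \eqref{eq:small}.

\begin{lemma}\label{lem:total}
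$\E\sum_j\sum_{b\ne j}w(j,b)\ge\mu R/30$.
\end{lemma}

\begin{proof}
Fix a color $u$. Let $A_u\eqdef\sum_ja_{u,j}$ and $\alpha(\varphi)\eqdef\E[A_u\mid\varphi_u=\varphi]$. By the derivative formula, $\alpha'(\varphi)=\E[A_u\sum_b(N_{u,b}-\rho_{u,b})\mid\varphi_u=\varphi]$. Since $a_{u,j}$ is a function of $N$ and $a_{u,j}N_{u,j}=a_{u,j}$, the contribution of $u$ to the expectation is
\begin{align*}
-\E\sum_j\sum_{b\ne j}a_{u,j}(N_{u,b}-\rho_{u,b})
&=\int g\cdot(\alpha-\alpha')\,d\varphi-\sum_j\E[a_{u,j}\rho_{u,j}]\\
&\ge\frac{\mu}{K}\Big(R\,\alpha(-\ln R)-\frac{\alpha(\ln\delta)}{\delta}-2\delta R\Big).
\end{align*}
Here we used $(g\alpha)'=g\cdot(\alpha'-\alpha)$, the bound $\E[a_{u,j}\rho_{u,j}]\le\E\rho_{u,j}^2$, and \eqref{eq:moments}. By \eqref{eq:small}, $\alpha(\ln\delta)\le\delta^2R$.

Now condition on $\varphi_u=-\ln R$. Each $\zeta_{u,b}$ is symmetric, so with probability at least $1/3$, at least $R/4$ blocks have $\zeta_{u,b}\ge0$ and hence $\rho_{u,b}\ge1/(R+1)$. Thus $u$ requests some block with probability at least $(1-e^{-1/8})/3>0.039$. Independently, by \eqref{eq:moments} and the Chernoff bound, with probability at least $1-R2^{-M}\ge0.99$ no block is requested by $M$ or more other colors. If both events hold, then $\kappa$ uses $u$, so $A_u\ge1$. Hence $\alpha(-\ln R)\ge0.038$. Summing over $u$ gives at least $\mu R(0.038-3\delta)\ge\mu R/30$.
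\end{proof}

A \emph{crossing chain} is a sequence of pairs $(j_1,I_1),\dots,(j_k,I_k)$ of blocks and dyadic intervals such that $I_1<\dots<I_k<j_1<\dots<j_k$ or $j_1<\dots<j_k<I_1<\dots<I_k$.

\begin{lemma}\label{lem:chain}
There is a fixed crossing chain such that, with probability $\beta_1\ge2^{-O(\Lambda)}$, we have $\Gamma(j_i,I_i)\ge\theta$ for all $i\in[k]$.
\end{lemma}

\begin{proof}
\emph{Many blocks have large total influence.} Call $j$ \emph{strong} if $\sum_{b\neq j}w(j,b)\ge\mu/60$. The set $[R]\setminus\{j\}$ is a disjoint union of $H$ dyadic intervals, so by Lemma~\ref{lem:signal} this sum never exceeds $H\lambda M\le52\mu\Lambda^3$. By Lemma~\ref{lem:total}, the expected number of strong blocks is at least $2\beta_0R$, where $\beta_0\eqdef1/(6240\Lambda^3)$. So with probability at least $\beta_0$, there are at least $\beta_0R$ strong blocks.

\emph{Single influences are small.} We have $|w(j,b)|\le\sum_uN_{u,j}|s_{u,b}|$, which is a sum of independent $[0,1]$-valued variables. By \eqref{eq:moments} and Cauchy--Schwarz, each has mean at most
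\[
\E[N_{u,j}(N_{u,b}+\rho_{u,b})]=2\E[\rho_{u,j}\rho_{u,b}]\le4\mu\delta/K .
\]
Put $\gamma\eqdef24\mu\delta$. Except with probability $R^22^{-\gamma}\le\beta_0/2$, we have $|w(j,b)|\le\gamma$ for all $j\ne b$. Thus both events hold with probability at least $\beta_0/2$. Fix a value of $N$ for which they do.

\emph{Finding a chain.} If $j$ is strong, the blocks on one side of $j$ have total influence at least $\mu/120$. Scan this side from left to right, and close an interval as soon as its total influence reaches $\gamma$. Every closed interval has influence less than $2\gamma$, and the remainder has influence less than $\gamma$. So we close at least $\mu/(240\gamma)-1/2\ge1/(6000\delta)$ intervals. Each is a disjoint union of at most $2H$ dyadic intervals, one of which satisfies $w(j,I)\ge\gamma/(2\Lambda)$. Call such a pair $(j,I)$ \emph{heavy}. As $\Lambda$ is large, the number of heavy pairs is at least $\beta_0R/(6000\delta)\ge2H^2kR$.

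For each heavy pair, $j$ and $I$ lie in opposite halves of a unique interval $B$ that is dyadic or equal to $[R]$. Classify the pairs by $|I|$, by $|B|$, and by the half that contains $j$. Some class has at least $kR$ pairs, so at least $k|B|$ pairs of this class share the same $B$. Number the blocks in one half of $B$, and the dyadic intervals of size $|I|$ in the other half, from left to right. The difference between the two numbers of a pair takes fewer than $|B|$ values. Hence $k$ heavy pairs have the same difference, and they form a crossing chain.

\emph{From influence to signal.} Given $N$, each $\Gamma(j_i,I_i)$ is a sum of at most $M$ independent signs. By Lemma~\ref{lem:signal}, its mean is at least $\gamma/(2\Lambda\lambda)=3\theta$. By Hoeffding's bound, all $k$ sums are at least $\theta$ with probability at least $1-ke^{-\Lambda^3/26}\ge1/2$. There are at most $(2R)^{2k}$ chains, so one fixed chain succeeds with probability at least $\beta_0/(4(2R)^{2k})$.
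\end{proof}

\subsection{Random Coding}\label{sec:coding}

\begin{proof}[Proof of Lemma~\ref{lem:class}]
Assume \eqref{eq:small}, and take the chain of Lemma~\ref{lem:chain}. We will construct a measurement that contradicts Lemma~\ref{lem:crossing}.

\emph{The code.} For $i\in[k]$, let $\Omega_i$ consist of all the variables $\xi_{u,I}$ with $I\subseteq I_i$ and $U_{u,b}$ with $b\in I_i$. Let $\Omega_0$ consist of all other sampled variables. The coloring of the blocks in $I_i$ depends only on $\Omega_0$ and $\Omega_i$. The coloring of the blocks outside $I_1\cup\dots\cup I_k$ depends only on $\Omega_0$.

Put $q\eqdef2^{\Lambda^2}$. Sample $\Omega_0$ once, and sample independent copies $\Omega_i^{(1)},\dots,\Omega_i^{(q)}$ of each $\Omega_i$. For $y\in[q]^k$, let $\kappa_y$ be the coloring determined by $\Omega_0$ and the $\Omega_i^{(y_i)}$, and let $A_y$ be its accepted set. We say that a set $A$ of colored positions \emph{passes test $(i,z)$}, for $z\in[q]$, if
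\[
-\sum_{x\in A\text{ in block }j_i}\sgn\xi^{(z)}_{u(x),I_i}\ge\theta .
\]
Here $u(x)$ is the color of $x$, which does not depend on $y$. Call $y$ \emph{good} if, for each $i$, the set $A_y$ passes test $(i,z)$ exactly when $z=y_i$.

Fix $y$. The set $A_y$ passes all the tests $(i,y_i)$ with probability $\beta_1$. If $z\neq y_i$, the signs in test $(i,z)$ are fair, independent of each other, and independent of $\kappa_y$. That test is then passed with probability at most $e^{-\Lambda^3/26}$. So $y$ is good with probability at least $\beta_1-kqe^{-\Lambda^3/26}\ge\beta\eqdef\beta_1/2$. Fix all the samples so that the set $Y$ of good tuples has size at least $\beta q^k$.

\emph{The measurement.} Choose a point $\tau_u$ for each color $u$ and a point $\tau'_x$ for each $x\in V$. For $x\notin V$, let $\tau'_x$ be the point already fixed. For a partial coloring $\chi$, let $v(\chi)$ be the value of $v$ when each position of color $u$ receives $\tau_u$ and each uncolored position $x$ receives $\tau'_x$. There are finitely many colorings and $\F$ is infinite, so we can choose the points such that $v(\chi)\ne0$ exactly when $\chi$ is alive. Let $G\in\cC(\ell,S)$ be the polynomial \eqref{eq:G} for this list of $K+\ell\le2\ell$ points. Write $e_u$ and $e'_x$ for the coordinate functionals of its letters.

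The senders are the intervals of $[\ell]$ spanned by $I_1,\dots,I_k$, and the receivers are those spanned by the blocks $j_1,\dots,j_k$. Let $t\in\F^*$. Outside the receivers, use the functional $e'_x+t^{2^x}e_u$ at a position $x$ that has color $u$ under $\kappa_y$, and $e'_x$ at an uncolored position. On the $i$-th sender this is a product functional depending only on $y_i$, and outside the parties it does not depend on $y$.

On the $i$-th receiver with label $z_i$, expand the same product as a sum over subsets $A$ of its colored positions, and keep the terms that pass test $(i,z_i)$. The test depends only on an integer $\sum_{x\in A}\epsilon_x\in[-M,M]$, for fixed signs $\epsilon_x$. By Vandermonde interpolation, its indicator is a linear combination of $2M+1$ functions $A\mapsto\prod_{x\in A}\omega^{\epsilon_x}$ with $\omega\in\F^*$. The measurement therefore has rank $2M+1$, and its outcome is
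\[
T_t(y,z)=\sum_{A}t^{\mathrm{wt}(A)}\,v(\kappa_y|_A)\prod_{i=1}^k\mathbf 1[A\text{ passes test }(i,z_i)],
\]
where $A$ ranges over the sets of positions colored by $\kappa_y$.

Let $c_t(y)\eqdef t^{-\mathrm{wt}(A_y)}/v(\kappa_y|_{A_y})$ for $y\in Y$, and $c_t(y)\eqdef0$ otherwise. By the definition of accepted sets, $c_t(y)T_t(y,z)$ is a polynomial in $1/t$. By the definition of good tuples, its constant term is $E_Y(y,z)$. Lemma~\ref{lem:crossing} now gives $q\le2^{O(\Lambda)}$ with an absolute constant, which contradicts $q=2^{\Lambda^2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:points}]
Start with $V=[\ell]$. Apply Lemma~\ref{lem:class}, give the resulting subset a common point that keeps $v$ nonzero, and remove the subset from $V$. After at most $26\Lambda^{33}\ln\ell+1=O(\Lambda^{34})$ steps, $V$ is empty.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:letters}]
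We may assume that $f$ has a nonzero homogeneous part $f_\ell$ of degree $\ell\ge1$. Let $v$ be its coefficient tensor, viewed as a multilinear form on $(\F^m)^\ell$. Then $G_{\vec\tau}$ is obtained from $f_\ell$ by the substitution $x_i\mapsto\sum_c(\tau_c)_iz_c$, so it lies in $\cC(\ell,s)$. Theorem~\ref{thm:points} gives a list of $O(\log^{34}(sd))$ points with $G_{\vec\tau}\ne0$. A linear substitution preserves degrees, so the image of $f$ is nonzero as well.
\end{proof}

\section{Algorithms for Identity Testing}\label{sec:alg}

In this section the field has characteristic $p>0$.

\subsection{Matrices with Scalar Leading Terms}

For a word $w$ and a tuple of matrices $X$, we write $w(X)$ for the corresponding product.

\begin{lemma}\label{lem:weyl}
Let $n=p^e$. There are $n\times n$ matrices $X(\tau)=(X_1(\tau),\dots,X_m(\tau))$, whose entries are polynomials in a point $\tau\in\F^a$ for some $a$, such that:
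\begin{compactenum}
\item on some coordinate subspace of $\F^a$, the entries of $X(\tau)$ are $mn^2$ distinct coordinates;
\item if $\Phi(\tau_1,\dots,\tau_\ell)\neq0$ is a linear combination of tensors $w_1(X(\tau_1))\otimes\dots\otimes w_\ell(X(\tau_\ell))$, then its homogeneous part of highest total degree is $v(\tau_1,\dots,\tau_\ell)\cdot I_n^{\otimes\ell}$ for a nonzero polynomial $v$.
\end{compactenum}
\end{lemma}

\begin{proof}
On the $n$-dimensional space $\F[y_1,\dots,y_e]/(y_1^p,\dots,y_e^p)$, let $U_i$ be multiplication by $y_i$, and let $D_i$ be $\partial/\partial y_i$. The latter is well defined in characteristic $p$. A nonzero invariant subspace contains $1$, as we see by differentiating a nonzero element according to a monomial of highest degree. It is therefore the whole space. By Burnside's theorem, the $U_i$ and $D_i$ generate all $n\times n$ matrices. Choose noncommutative polynomials $B_{jj'}$ such that the $B_{jj'}(U,D)$ are the matrix units. For $\tau=(\alpha,\beta,\gamma)\in\F^e\times\F^e\times\F^{mn^2}$, put
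\[
X_i(\tau)\eqdef\sum_{j,j'}\gamma_{ijj'}\,B_{jj'}(U+\alpha,D+\beta),
\]
where $U+\alpha$ denotes the tuple $(U_i+\alpha_iI_n)_i$, and similarly for $D+\beta$. Setting $\alpha=\beta=0$ proves item 1.

The $2e$ shifted operators commute, except that $[D_i+\beta_i,U_i+\alpha_i]=I_n$. Hence every $w(X(\tau))$ is an $\F$-linear combination of ordered monomials $\gamma^{\mathbf c}(U+\alpha)^{\mathbf a}(D+\beta)^{\mathbf b}$. The highest-degree part of such a monomial is $\gamma^{\mathbf c}\alpha^{\mathbf a}\beta^{\mathbf b}I_n$. Write $\Phi$ as a combination of distinct tensor products of ordered monomials. Their highest-degree parts are distinct scalar monomials times $I_n^{\otimes\ell}$, so those of maximum degree cannot cancel.
\end{proof}

\subsection{Squaring the Degree}

\begin{lemma}\label{lem:square}
Let $n$ be a power of $p$ with $2\le n\le d\le L^2$, and put $S'\eqdef Sd^{16}$. Suppose that for $1\le e\le L$, no nonzero member of $\cC(e,S')$ is an identity of $\Mat_n$. Then no nonzero $f\in\cC(d,S)$ is an identity of $\Mat_{Cn}$, where $C=O(\log^{34}(S'L))$.
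\end{lemma}

\begin{proof}
Put $\ell\eqdef\lceil d/L\rceil\le L$, and take $X(\tau)$ from Lemma~\ref{lem:weyl}. Writing $f_w$ for the coefficient of the word $w$, define
\[
\Phi(\tau_1,\dots,\tau_\ell)\eqdef\sum_wf_w\sum_{w=w_1\cdots w_\ell}w_1(X(\tau_1))\otimes\dots\otimes w_\ell(X(\tau_\ell)).
\]
The inner sum is over factorizations in which $w_2,\dots,w_\ell$ are nonempty. We will apply Lemma~\ref{lem:subst} only with $r\le2d^2$, in which case its bound is at most $128Sd^9\le S'$.

\emph{Step 1: $\Phi$ is nonzero.} Divide $[d]$ into $\ell$ consecutive segments of lengths $d_1,\dots,d_\ell\in[L]$. We choose functionals $\psi_1,\dots,\psi_\ell$ on these segments, each of the form $w\mapsto w(Y)_{jj'}$ for some tuple $Y$ of $n\times n$ matrices, such that $(\psi_1\otimes\dots\otimes\psi_\ell)(f)\ne0$.

Suppose that applying $\psi_1,\dots,\psi_{b-1}$ leaves a nonzero tensor. Extract the coefficient of a suitable word on the segments after $b$, so that a nonzero polynomial $h$ of degree $d_b$ remains. We can write
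\[
h=\sum_{i_1,\dots,i_d}f_{x_{i_1}\cdots x_{i_d}}\,(W_{1,i_1}\cdots W_{d,i_d})_{11}
\]
for $n\times n$ matrices $W_{j,i}$. Before segment $b$, these are the matrices defining the functionals, with matrix units absorbed at the ends of each segment to select the right entry. Inside segment $b$ they are $x_iI_n$, and after it they are $I_n$ or $0$. Placing $W_{j,i}$ in block $(j-1,j)$ of a matrix of dimension $(d+1)n$, we see from Lemma~\ref{lem:subst} that $h\in\cC(d_b,S')$. By hypothesis, some entry of some $h(Y)$ is nonzero, and this defines $\psi_b$.

Restrict every $\tau_b$ to the subspace in item 1 of Lemma~\ref{lem:weyl}. The part of $\Phi$ of multidegree $(d_1,\dots,d_\ell)$ comes only from factorizations with these lengths. One of its entries takes the value $(\psi_1\otimes\dots\otimes\psi_\ell)(f)$, so $\Phi\neq0$. By item 2, the highest-degree part of $\Phi$ is $v\cdot I_n^{\otimes\ell}$ with $v\ne0$. Let $\Delta$ be its degree.

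\emph{Step 2: $f$ simulates $G_{\vec\tau}$.} Let $\vec\tau=(\tau_1,\dots,\tau_{C'})$ be a list of at most $2\ell$ points, let $t\in\F$, and let $Z_1,\dots,Z_{C'}$ be $n\times n$ matrices. Let $Z$ be the $C'\times C'$ block matrix in which every block row is $(Z_1,\dots,Z_{C'})$. Define
\[
M_i\eqdef(I+Z)\cdot\operatorname{diag}\big(X_i(t\tau_1),\dots,X_i(t\tau_{C'})\big),\qquad
P\eqdef(Z_1,\dots,Z_{C'})\cdot f(M)\cdot(I_n,\dots,I_n)^{\top}.
\]
When we expand a word in the $M_i$, each factor $Z$ starts a new nonempty segment. So the part of $P$ of degree $\ell$ in the $Z_c$ is
\[
P_\ell=\sum_{c_1,\dots,c_\ell}\sum_wf_w\sum_{w=w_1\cdots w_\ell}Z_{c_1}w_1(X(t\tau_{c_1}))\cdots Z_{c_\ell}w_\ell(X(t\tau_{c_\ell})).
\]
The summand for $(c_1,\dots,c_\ell)$ is the image of $\Phi(t\tau_{c_1},\dots,t\tau_{c_\ell})$ under the linear map $A_1\otimes\dots\otimes A_\ell\mapsto Z_{c_1}A_1\cdots Z_{c_\ell}A_\ell$. With $G_{\vec\tau}$ as in \eqref{eq:G}, it follows that
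\begin{equation}\label{eq:lead}
P_\ell=t^\Delta G_{\vec\tau}(Z_1,\dots,Z_{C'})+(\text{terms of lower degree in }t).
\end{equation}

\emph{Step 3: two uses of \eqref{eq:lead}.} The same calculation holds for $Z_c=z_cI_n$, where the $z_c$ are noncommuting variables. By Lemma~\ref{lem:subst}, the $(1,1)$ entry of $P_\ell$ then lies in $\cC(\ell,S')$ for every $t$. Hence $G_{\vec\tau}\in\cC(\ell,S')$. Theorem~\ref{thm:points} therefore applies to $v$, and gives a list $\vec\tau$ of $C'\le\min(C,\ell)$ points with $G_{\vec\tau}\ne0$.

As $\ell\le L$, the hypothesis provides $n\times n$ matrices $Z_c$ over $\F$ with $G_{\vec\tau}(Z_1,\dots,Z_{C'})\ne0$. If $f$ were an identity of $\Mat_{Cn}$, then $P$ would vanish for all $t$ and all $Z_c$, and so would its homogeneous part $P_\ell$. This contradicts \eqref{eq:lead}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We work over the algebraic closure. Put $j^*\eqdef\lceil\log\log d\rceil$ and $B\eqdef\log s+32\cdot2^{j^*}=O(\log(sd))$. Let $Q\ge3$ be the least power of $p$ that is at least the value $C$ of Lemma~\ref{lem:square} whenever $\log(S'L)\le B$. Then $Q=O(pB^{34})$. We prove the following statement by induction on $j\ge0$:
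\begin{quote}
If $1\le d'\le2^{2^j}$ and $\log S+32\cdot2^j\le B$, then no nonzero member of $\cC(d',S)$ is an identity of $\Mat_{Q^{j+1}}$.
\end{quote}
For $j=0$ this holds because $Q>d'$. Let $j\ge1$, $n\eqdef Q^j$, and $L\eqdef2^{2^{j-1}}$. If $n>d'$, there is again nothing to prove. Otherwise $S'=S(d')^{16}$ satisfies
\[
\log S'+32\cdot2^{j-1}\le\log S+32\cdot2^j\le B .
\]
Thus $\log(S'L)\le B$, and the statement for $j-1$ supplies the hypothesis of Lemma~\ref{lem:square}. The lemma gives the statement for $j$.

A nonzero constant is not an identity. Any other $f$ as in the theorem has a nonzero homogeneous part in $\cC(d',s)$ for some $1\le d'\le d$. So we may take $N\eqdef Q^{j^*+1}$.
\end{proof}

\subsection{The Test}\label{sec:test}

\begin{proof}[Proof of Corollary~\ref{cor:alg}]
Construct an extension field of degree $O(\log d)$ with at least $2d$ elements. Over a fixed finite field, this takes deterministic time polynomial in $\log d$ \cite{Sho90}. Query the circuit on independent uniform $N\times N$ matrices over this extension, with $N$ as in Theorem~\ref{thm:main}, and accept if the answer is the zero matrix.

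Completeness is immediate. If $f\ne0$, then by Theorem~\ref{thm:main} some entry of the answer is a nonzero polynomial of degree at most $d$ in the entries of the query. By the Schwartz--Zippel lemma, it vanishes with probability at most $1/2$.

The evaluation takes $O(sN^3)$ field operations, and $\log N=O(\log\log d\cdot\log\log(sd))$. This is $O(\log s)$ when $\log\log d=O(\sqrt{\log s})$, and $O(\log^2s)$ when $d\le2^s$.
\end{proof}

\begin{thebibliography}{CHNVZ25}

\bibitem[AJMR16]{AJMR16} V.~Arvind, P.~Joglekar, P.~Mukhopadhyay, and S.~Raja. Identity testing for $+$-regular noncommutative arithmetic circuits. arXiv:1611.07235, 2016.

\bibitem[AJMR17]{AJMR17} V.~Arvind, P.~Joglekar, P.~Mukhopadhyay, and S.~Raja. Randomized polynomial time identity testing for noncommutative circuits. In \emph{STOC}, 2017.

\bibitem[AL50]{AL50} S.~A. Amitsur and J.~Levitzki. Minimal identities for algebras. \emph{Proc. Amer. Math. Soc.}, 1, 1950.

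\bibitem[AMS08]{AMS08} V.~Arvind, P.~Mukhopadhyay, and S.~Srinivasan. New results on noncommutative and commutative polynomial identity testing. In \emph{CCC}, 2008.

\bibitem[BLM$^+$26]{BLM26} S.~Bhardwaj, F.~Lakhani, P.~Mukhopadhyay, R.~Saptharishi, P.~Shastri, and A.~K. Sinhababu. Hitting sets from derivations: Waring rank and noncommutative ABPs. arXiv:2609.34436, 2026.

\bibitem[BR24]{BR24} G.~V. Sumukha Bharadwaj and S.~Raja. Randomized black-box PIT for small depth $+$-regular non-commutative circuits. arXiv:2411.06569, 2024.

\bibitem[BW05]{BW05} A.~Bogdanov and H.~Wee. More on noncommutative polynomial identity testing. In \emph{CCC}, 2005.

\bibitem[CHNVZ25]{CHNVZ25} M.~Christandl, K.~Hoeberechts, H.~Nieuwboer, P.~Vrana, and J.~Zuiddam. Asymptotic tensor rank is characterized by polynomials. In \emph{STOC}, 2025.

\bibitem[FS13]{FS13} M.~Forbes and A.~Shpilka. Quasipolynomial-time identity testing of non-commutative and read-once oblivious algebraic branching programs. In \emph{FOCS}, 2013.

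\bibitem[HWY11]{HWY11} P.~Hrube\v{s}, A.~Wigderson, and A.~Yehudayoff. Non-commutative circuits and the sum-of-squares problem. \emph{J. Amer. Math. Soc.}, 24, 2011.

\bibitem[LS26]{LS26} Lakhani and Saxena, 2026. As reported in Z.~Lu, Explicit matrix hitting points for noncommutative algebraic branching programs, arXiv:2610.37677.

\bibitem[OAI26]{OAI26} OpenAI. Two manuscripts on arithmetic circuit lower bounds, November 2026. References OAI26a (Theorem~1.1 and Lemma~2.1) and OAI26b (Theorem~3.1) of \cite{Raz26}.

\bibitem[OAI26h]{OAI26h} OpenAI. One rational matrix hitting point for noncommutative formulas; Uniform matrix hitting points in every positive characteristic. Preprints, github.com/openai/math, 2026.

\bibitem[Raz26]{Raz26} R.~Raz. Exponential lower bounds for non-commutative circuits. arXiv:2612.06725, 2026.

\bibitem[Rev73]{Rev73} P.~Revoy. Alg\`ebres de Weyl en caract\'eristique $p$. \emph{C. R. Acad. Sci. Paris}, 276, 1973.

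\bibitem[RS05]{RS05} R.~Raz and A.~Shpilka. Deterministic polynomial identity testing in non-commutative models. \emph{Comput. Complexity}, 14, 2005.

\bibitem[Sch80]{Sch80} J.~T. Schwartz. Fast probabilistic algorithms for verification of polynomial identities. \emph{J. ACM}, 27, 1980.

\bibitem[Sho90]{Sho90} V.~Shoup. New algorithms for finding irreducible polynomials over finite fields. \emph{Math. Comp.}, 54, 1990.

\bibitem[Zip79]{Zip79} R.~Zippel. Probabilistic algorithms for sparse polynomials. In \emph{EUROSAM}, 1979.

\end{thebibliography}

\end{document}
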